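\documentclass[12pt]{article}
\usepackage{amssymb, amsmath}
\renewcommand{\thesubsection}{\arabic{subsection}}
\newenvironment{proof}{{\bf Proof}:}{\vskip 5mm }
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{cor}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\sr}{\rightarrow}
\newcommand{\zz}{{\bf Z}}
\newcommand{\qq}{{\bf Q}}
\newcommand{\A}{{\bf A}}
\newcommand{\PP}{{\bf P}}
\newcommand{\gm}{{\bf G}_m}
\newcommand{\oo}{\otimes}
\newcommand{\OO}{{\cal O}}
\newcommand{\NN}{{\cal N}}
\newcommand{\XX}{{\cal X}}
\newcommand{\K}{{\sf K}}
\newcommand{\colim}{\mathop{\rm colim}}
\numberwithin{equation}{subsection}
\begin{document}
\begin{center}
{\Large\bf Motives over regular simplicial schemes}\\
\vskip 4mm
\end{center}
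\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 4mm
\tableofcontents

\subsection{Introduction}
The purpose of this paper is to remove the hypothesis of equal characteristic from the theory of Tate motives developed by Voevodsky in \cite{simp}.

We keep the conventions of that paper. Thus schemes are disjoint unions of separated noetherian schemes of finite dimension, and $DM^{eff}_-(\XX)$ is the category of effective motives over a simplicial scheme $\XX$ which is built there from finite correspondences. For an abelian group $A$ it gives two kinds of motivic cohomology:
$$H^{a,q}(\XX,A)=Hom(\zz,A(q)[a]),$$
$$H^{a,q}_{stable}(\XX,A)=\colim_n Hom(\zz(n),A(q+n)[a]).$$
Voevodsky proves cancellation for Tate objects, and so the equality of these groups, when $\XX$ is smooth over a perfect field \cite[Cor.~5.5]{simp}. In \cite[Remark 5.6]{simp} he extends this to regular schemes of equal characteristic, and states the expectation that it holds for all regular simplicial schemes, though not for general ones.

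We prove that this is so, with no primes inverted, and for a larger class of motives. Let ${\cal V}\sr\XX$ be a cartesian morphism of simplicial schemes whose terms are smooth and projective. The presheaves $\zz_{tr}({\cal V}_i)$ define an object $M({\cal V})$. Let $DP(\XX)$ be the thick subcategory of $DM^{eff}_-(\XX)$ generated by all the objects $A\oo M({\cal V})$. It contains the category $DT(\XX)$ of Tate motives.

\begin{theorem}\label{main}
Let $\XX$ be a simplicial scheme with regular terms. For any $K$ in $DM^{eff}_-(\XX)$ and any $N$ in $DP(\XX)$ the map
$$Hom(K,N)\sr Hom(K(1),N(1))$$
is an isomorphism.
\end{theorem}

\begin{cor}\label{tate}
For $\XX$ as above and $q,q'\ge 0$ one has
$$Hom(\zz(q')[a'],A(q)[a])=\left\{\begin{array}{ll}0&\mbox{\rm for $q<q'$}\\ H^{a-a',q-q'}(\XX,A)&\mbox{\rm for $q\ge q'$.}\end{array}\right.$$
In particular the effective and the stable motivic cohomology of $\XX$ coincide.
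\end{cor}

These results are deduced from a moving lemma. Below $C_*$ is the Suslin complex and $CH^q(-,n)$ are the higher Chow groups of Bloch and Levine.

\begin{theorem}\label{chow}
Let $X$ be a regular quasi-projective scheme over $\zz_{(p)}$ and $V$ a smooth projective $X$-scheme of relative dimension $q$. Then
$$H_n(C_*\zz_{tr}(V)(X))\cong Hom_{DM^{eff}_-(X)}(\zz[n],M(V))\cong CH^q(V,n),$$
and $H^{a,q}(X,\zz)\cong CH^q(X,2q-a)$.
\end{theorem}

Over a field, moving lemmas of this kind go back to Friedlander and Lawson \cite{FL} and to Friedlander, Suslin and Voevodsky \cite{VSF}, and cancellation is proved in \cite{canc}. The closest earlier work known to us is Levine's \cite{smooth}, which extends the Friedlander--Lawson--Voevodsky lemmas to regular semi-local bases containing a field and obtains a limited cancellation theorem for smooth projective motives. Framed motives over bases of dimension one are studied in \cite{DKO}. The theories of \cite{Sp} and \cite{BEM} exist over any base, but they are stable by construction and are not defined by finite correspondences. The essential case for us is that of ramified regular schemes. They cannot be approximated by smooth ones, and Gersten injectivity with finite coefficients can fail for them \cite{Feld}.

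The proof has two parts. In Sections \ref{s2} and \ref{s3} we show how to move one cycle on a regular scheme. The result depends on choices, so it cannot be applied to a chain whose faces cancel each other. In Sections \ref{s4} and \ref{s5} we show that a cohomology class which comes from algebraic cobordism is described by one cycle disjoint from the faces, and that such classes suffice. The last point uses the integral Hopkins--Morel isomorphism, proved in the recent preprint \cite{BH} of Bachmann and Hopkins.

Several ideas are borrowed. Section \ref{s2} combines MacLane's key polynomials \cite{ML} with Tevelev's compactifications of subvarieties of tori \cite{Te}; for a related local result see \cite{Po2}. Blowing up in order to write a cycle as an equidimensional push-forward of an intersection of divisors is an idea of Koll\'ar and Voisin \cite{KV}. Toric modifications of a simplex and the corresponding subdivisions come from the localization theorems of Bloch \cite{Bl} and Levine \cite{loc}.

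\subsection{Complete intersection models}\label{s2}
\begin{proposition}\label{lci}
Let $\Phi$ be a finite set of non-zero elements of the field $\qq(x_1,\dots,x_n)$. There is an integral projective $\zz$-scheme $Y$ with this function field such that the local rings of $Y$ are complete intersections and every element of $\Phi$ defines a morphism $Y\sr\PP^1$.
\end{proposition}
\begin{proof}
Put $K_j=\qq(x_1,\dots,x_j)$. We choose a finite set $L_0$ of primes and, for $j\ge1$, a finite set $L_j\ni x_j$ of monic irreducible polynomials in $K_{j-1}[x_j]$. Call an element of $K_n^*$ a monomial if, up to sign, it is a product of integer powers of members of $L=\bigcup L_j$. We require that the elements of $\Phi$ be monomials, and that for $f,\psi\in L_j$ with $\deg\psi\le\deg f$ the non-zero coefficients of the expansion
$$f=\sum_k a_k\psi^k,\qquad \deg a_k<\deg\psi,$$
be monomials. Such sets are constructed by descending induction on $j$ and, for fixed $j$, on $\deg\psi$. Indeed, factoring $a_k$ produces only polynomials of degree less than $\deg\psi$ and an element of $K_{j-1}$. Order each $L_j$ by non-decreasing degree, starting with $x_j$.

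Let $m=|L|$ and let ${\bf T}$ be the split torus over $\zz$ with coordinates $z_f$, $f\in L$. Regard each $a_k$ as a signed monomial in these coordinates and put
$$F_l=z_l-l\quad(l\in L_0),\qquad F_{f,\psi}=z_f-\sum_k a_k(z)z_\psi^k\quad(\psi<f\mbox{ in }L_j).$$
Suppose that for each $f\in L_j-\{x_j\}$ an element $\psi(f)<f$ has been chosen. Then the $m-n$ Laurent polynomials $F_l$, $F_{f,\psi(f)}$ generate the kernel of $\OO({\bf T})\sr K_n$. This is so because each of them expresses a new variable through the earlier ones, so that the quotient is a localization of $\zz[x_1,\dots,x_n]$. Let $Y^\circ\subset{\bf T}$ be the subscheme which they define.

Choose a smooth projective toric compactification $\bar{\bf T}$ of ${\bf T}$ over $\zz$ on which the monomials of $\Phi$, and all ratios of monomials occurring in any $F_l$ or $F_{f,\psi}$, extend to morphisms to $\PP^1$. This only asks that the fan refine a finite arrangement of hyperplanes. Let $Y$ be the closure of $Y^\circ$ in $\bar{\bf T}$. We show that it is a complete intersection at a given point $y$. Let $O$ be the orbit containing $y$ and $t_1,\dots,t_r$ the toric coordinates which define $O$ near $y$.

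If $F$ is one of our Laurent polynomials, one of its monomials divides all the others at $y$. Let $\tilde F$ be the quotient of $F$ by this monomial, and let $in(F)$ be the sum of the terms of $F$ whose monomials differ from it by a unit at $y$. The pull-back of $\tilde F|_O$ along the faithfully flat projection ${\bf T}\sr O$ is a monomial times $in(F)$.

We now choose $\psi(f)$ depending on $y$. Call $x_j$ a key. Going through $L_j$ in order, let $\psi(f)$ be the last key before $f$, and call $f$ a key if $z_f$ does not occur in $in(F_{f,\psi(f)})$. If $f$ is not a key, the equation $in(F_{f,\psi(f)})=0$ expresses $z_f$ through earlier variables. If $f$ is a key, it is a non-trivial polynomial equation for $z_{\psi(f)}$ whose non-zero coefficients are signed monomials in the variables preceding $\psi(f)$. Give the variables of $L_0,\dots,L_{j-1}$ non-zero values in an algebraically closed field. By induction, the variables of $L_j$ before the last key then have finitely many possible values, and each variable after the last key is determined by the earlier ones. So the solutions in these variables form a set of dimension at most one.

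Each $in(F_l)$ is $z_l-l$, $z_l$ or $-l$, so these equations define a scheme of dimension at most one in $\gm^{L_0}$. Altogether the $m-n$ equations $in(F)=0$ define a subscheme of ${\bf T}$ of dimension at most $n+1$, that is, of codimension at least $m-n$. Hence the $t_i$ and the corresponding $\tilde F$ together form a regular sequence in $\OO_{\bar{\bf T},y}$. The quotient by the $\tilde F$ is therefore a complete intersection in which $t_1\cdots t_r$ is not a zero divisor. Inverting this element gives a localization of $\OO(Y^\circ)$. It follows that the quotient is $\OO_{Y,y}$.
\end{proof}

\subsection{Moving one cycle}\label{s3}
In Sections \ref{s3}--\ref{s5} we fix a prime $p$ and put $R=\zz_{(p)}$. All schemes are quasi-projective over $R$ and products are taken over $R$. We let $R_\nu$ denote a local finite \'etale $R$-algebra of degree $\nu$. For intersections with pseudo-divisors see \cite[Ch.~2 and 20.1]{Fu}.

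\begin{definition}\label{pres}
Let $W$ be an integral closed subscheme of codimension $n>0$ in a connected regular scheme $M$. A presentation of $W$ consists of a projective local complete intersection morphism $f:B\sr M$ of constant, possibly negative, relative dimension $d$, line bundles $L_1,\dots,L_{d+n}$ on $B$, and sections $s_1,\dots,s_a$ of the first $a$ of them, such that:
\begin{enumerate}
\item the common zero locus of all the $s_i$, which is $B$ if $a=0$, lies over $W$;
\item for $x\in M-W$ and $I\subset\{1,\dots,a\}$ the common zero locus in $B_x$ of the $s_i$, $i\in I$, has dimension at most $d-|I|$;
\item $f_*(D_1\cdots D_{d+n}\cdot[B])=[W]$ in the Chow group of $W$, where $D_i$ is the pseudo-divisor of $(L_i,s_i)$ for $i\le a$ and of $(L_i,0)$ for $i>a$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{flat}
Every $W$ has a presentation in which all fibers of $f$ have dimension at most $d$.
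\end{lemma}
\begin{proof}
Embed $W$ in a projective space and let $c>0$ be the codimension of its closure $\bar W$ in $\PP^k_\zz$. Apply Proposition \ref{lci} to the ratios of the coordinates and the ratios of forms of equal degree defining $\bar W$. We get a birational morphism $Y\sr\PP^k_\zz$ which factors through the blow-up of $\bar W$. The inverse image $E$ of $\bar W$ is a Cartier divisor, so its local rings are complete intersections. Over the generic point of $\bar W$ the exceptional divisor of the blow-up is $\PP^{c-1}$. By the projection formula $(-E)^{c-1}\cdot[E]$ therefore pushes forward to $[\bar W]$. Let $B$ be the part of $E$ over $W$. Since $M$ is regular, $B\sr M$ is a local complete intersection morphism. With $a=0$ and $c-1$ copies of $\OO(-E)$ it is a presentation.

Suppose now that the fibers of a presentation have dimension at most $d+\epsilon$, where $\epsilon>0$. We construct another one with $\epsilon-1$ in place of $\epsilon$. Embed $B$ as a closed subscheme in the product of $M$ with several projective spaces in such a way that the $L_i$ extend. Over this product take the fiber product $P$ of the $\PP^1$-bundles compactifying $L_1,\dots,L_a$, and embed $B$ in $P$ by $(s_1,\dots,s_a)$. Then $P$ is smooth and projective over $M$, of some relative dimension $d'$, and the pairs $(L_i,s_i)$ are the restrictions of the zero sections, which form a relative normal crossing divisor. The embedding is regular of codimension $r=d'-d$, and we may assume that $r\ge2$.

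Let $B'$ be the blow-up of $B$ in $P$ and $E'\sr B$ the exceptional $\PP^{r-1}$-bundle. Then $B'\sr M$ is a local complete intersection morphism of relative dimension $d'$. Take on $B'$ the pull-backs from $P$ of the extended bundles and sections, the bundle $\OO(E')$ with its canonical section, and $r-1$ copies of $\OO(-E')$. Condition 1 is clear. Condition 3 holds since $E'\cdot(-E')^{r-1}\cdot[B']$ pushes forward to $[B]$. Over $x\notin W$ the zero locus of the $s_i$, $i\in I$, has dimension at most $d'-|I|$ outside $E'$ and at most $d-|I|+r-1=d'-|I|-1$ in $E'$. This gives condition 2. Finally, all fibers of $B'$ have dimension at most $\max(d',d+\epsilon+r-1)=d'+\epsilon-1$.
\end{proof}

For a subset or a cycle on $M\times\A^1$, a subscript $\lambda$ denotes its fiber at $\lambda\in\A^1$.

\begin{proposition}\label{move}
Let $W$ be a cycle of codimension $n>0$ on a regular scheme $M$, and $F\subset M$ a closed subset disjoint from its support. Let $\Lambda\subset M\times Y$ be a closed subset whose fibers over $Y$ have dimension at most $n$. For every sufficiently large $\nu$ there are, after base change to $R_\nu$, a closed subset $C\subset M\times\A^1$ and a cycle ${\cal W}$ of codimension $n$ supported on $C$ such that:
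\begin{enumerate}
\item $C\subset M\times\A^1$ and $C_0\subset M$ have codimension at least $n$, and ${\cal W}_0=W$;
\item $C\cap(F\times\A^1)=(C_1\cap F)\times\A^1$;
\item $\Lambda\cap(C_1\times Y)$ has finite fibers over $Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that $W$ is integral and $M$ connected. Take a presentation as in Lemma \ref{flat} and an integer $m>\dim Y$. Let $A$ be a high power of an ample bundle on $B$. Our parameters are sections $\alpha_i$ of $A$ and $\beta_i$ of $L_i\oo A$ for $1\le i\le d+n$, where $\beta_i$ vanishes on $f^{-1}(F)$ if $i\le a$. We let them vary in an affine space over $R$ so large that they take arbitrary values at any $m$ distinct geometric points, subject only to this vanishing. Put
$$h_i=s_i\alpha_i+\lambda\beta_i\quad(i\le a),\qquad h_i=\beta_i\quad(i>a).$$
Let $C$ be the image of the subset of $B\times\A^1$ where all $\alpha_ih_i$ vanish, and put
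$${\cal W}=(f\times Id)_*\Bigl(\prod_i(div(h_i)-div(\alpha_i))\cdot[B\times\A^1]\Bigr)$$
in the Chow group of $C$. Condition 2 is clear.

Work over an algebraically closed field over $R$. Fix $\lambda$ and $m'\le m$ distinct points of $M$, which we assume to lie outside $W$ if $\lambda=0$. We claim that the parameters for which all these points lie in $C_\lambda$ have codimension at least $m'n$. Let $x$ be one of the points and $y\in B_x$. If $x\in F$ or $\lambda=0$, in which case $x\notin W$, put $I(y)=\{i\le a:s_i(y)=0\}$. Otherwise put $I(y)=\emptyset$. Each $i\notin I(y)$ gives a non-trivial condition $\alpha_i(y)h_i(y)=0$, and the conditions for different $i$ or different $x$ are independent. Thus $y$ imposes $d+n-|I(y)|$ conditions, while the points $y$ with $I(y)=I$ form a set of dimension at most $d-|I|$. This proves the claim.

Apply it over each of the two points of $Spec(R)$. The case $m'=1$ shows that for general parameters $C-W\times\{0\}$ and $C_0-W$ have codimension at least $n$. The $m$-tuples of distinct points in one fiber of $\Lambda\sr Y$ form a space of dimension at most $\dim Y+mn$. So for general parameters the tuples contained in $C_1$ form a space of dimension at most $\dim Y<m$, which excludes an infinite fiber. These requirements hold on a dense open subset of each of the two fibers of the parameter space. For large $\nu$ the subset in the closed fiber has a point over ${\bf F}_{p^\nu}$. Its lifts to $R_\nu$ are Zariski dense in the generic fiber, so one of them satisfies all the requirements.

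For this choice ${\cal W}$ and ${\cal W}_0$ are cycles. At $\lambda=0$ the pseudo-divisor $div(h_i)-div(\alpha_i)$ has line bundle $L_i$, and for $i\le a$ it is $D_i$ with an enlarged support. Hence ${\cal W}_0$ is supported on $W$, and it equals $W$ by condition 3 of Definition \ref{pres}.
\end{proof}

\subsection{Cohomology away from finite subschemes}\label{s4}
Limits and colimits of spaces and spectra are understood in the homotopical sense. For $E$ in the stable motivic homotopy category $SH(R)$ and a closed subset $Z$ of a smooth scheme $S$ we write $\Gamma(S,E)$ and $\Gamma_Z(S,E)$ for the spectra of sections without and with supports. For a presheaf $F$ of spaces or spectra on smooth schemes, $|F|$ is the realization of $F(\Delta^\bullet)$. The functor $|-|$ commutes with colimits and takes affine spaces to contractible spaces.

Let $H$ be Spitzweck's motivic cohomology spectrum \cite{Sp}. In this section and the next, $H^{a,n}$ denotes the cohomology which it represents. It is an oriented ring spectrum, and by \cite{Sp} and \cite{loc} the group $H^{a,n}_Z(S)$ is the $(2n-a)$-th higher Chow group of $Z$, for cycles of codimension $n$ in $S$. So $H^{2n,n}_Z(S)$ is generated by classes of cycles. If $Z$ has codimension at least $n$, it is the group of such cycles and $H^{a,n}_Z(S)=0$ for $a\ne2n$. When intersections are proper, pull-backs and products of cycle classes are given by the Tor formula. Since the groups are torsion free this can be checked rationally, where $H$ is the Beilinson spectrum \cite{Sp} and the class of an integral subscheme is the leading term of the Chern character of its structure sheaf.

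Fix a smooth scheme $T$, a smooth projective scheme $Q$ of relative dimension $k$, and a regular closed subscheme $V\subset T\times Q$ of pure codimension $c>0$, possibly empty. Call an integer $j$ {\em large} if $j>k$ and the fibers of $V\sr T$ have dimension at most $j-c$. For a smooth $Y$ put
$$\NN_E(Y)=\colim_Z\ \Gamma\bigl((Y\times(T\times Q-V))-Z,\ E\bigr),$$
where $Z$ runs through the closed subsets of $Y\times T\times Q$ finite over $Y\times T$. The functor $E\mapsto|\NN_E|$ is exact and commutes with colimits. The following theorem will be proved in Section \ref{s5}.

\begin{theorem}\label{vanish}
If $j$ is large then $|\NN_{H(j)}|=0$.
\end{theorem}

In this section we carry out the geometric part of the proof.

\begin{lemma}\label{res}
Let $U$ be smooth, let ${\cal B}\sr U\times\A^b$ be a smooth morphism with a section over $U\times\{0\}$, and let ${\cal B}^\circ$ be the inverse image of $U\times\gm^b$. The iterated residue
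$$\Gamma(U\times\gm^b,E)\sr\Gamma(U,E(-b)[-b])$$
factors through $\Gamma({\cal B}^\circ,E)$, compatibly with base change in $U$.
\end{lemma}
\begin{proof}
Consider in $SH(U)$ the cube formed by the suspension spectra of the open subsets of ${\cal B}$ on which given coordinates of $\A^b$ are invertible. By homotopy purity \cite{MV} its total fiber is ${\cal B}_{0+}\wedge\gm^{\wedge b}$, where ${\cal B}_0$ is the fiber over $0$. This gives a morphism ${\cal B}_{0+}\wedge\gm^{\wedge b}\sr{\cal B}^\circ_+$, natural for smooth morphisms, which for ${\cal B}=U\times\A^b$ defines the residue. Compose it with the section.
\end{proof}

Let $j$ be large. Let $P$ be the blow-up of $V$ in $T\times Q$ and $D$ the exceptional divisor. Both are regular, and the fibers of $P\sr T$ have dimension at most $j-1$. Let $\pi:G\sr Spec(R)$ be smooth and projective of relative dimension $g$, let $b\ge1$, and put
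$$n=j+g+b.$$
Given $Y$ and $Z$ as above, let $\bar U\subset Y\times P\times G$ be the complement to the inverse image of $Z$, and $U\subset\bar U$ the complement to $D$. Let $\bar J\sr\bar U$ be a torsor under a vector bundle, $J$ its restriction to $U$, and
$$S=J\times\gm^b.$$
The schemes $U$ and $S$ are smooth. For $E$ in $SH(G)$, homotopy invariance and the residue give a map
\begin{equation}\label{resmap}
\Gamma(S,E)\sr\Gamma(U,E(-b)[-b])\sr\NN_{\pi_*E(-b)[-b]}(Y)
\end{equation}
which is natural when the data are pulled back along morphisms $Y'\sr Y$.

Take $Y=\Delta^l$ and let $\K$ be a simplicial subcomplex of the $l$-simplex. For a face $\sigma$ let $S_\sigma$ be the part of $S$ over $\Delta^\sigma$. Let $\Delta_\K$ and $S_\K$ be the colimits of the presheaves $\Delta^\sigma$ and $S_\sigma$ over $\sigma\in\K$. Then $|\Delta_\K|\simeq\K$. By (\ref{resmap}) a class in $H^{2n-1,n}(S_\K)$ defines a map
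\begin{equation}\label{kmap}
\Delta_\K\sr\Omega^\infty\NN_{E_0},\qquad E_0=\pi_*H(n-b)[2n-1-b].
\end{equation}

\begin{proposition}\label{geom}
Suppose that this class is the restriction of a class $u$ defined on an open neighborhood of $\bigcup_{\sigma\in\K}S_\sigma$ in $S$. Then for all large $\nu$ the induced map $\K\sr\Omega^\infty|\NN_{E_0}(-\oo R_\nu)|$ is homotopic to a constant.
\end{proposition}
\begin{proof}
{\em Step 1: the cycle.} Let $Y_0$ be the scheme of idempotent matrices of size $l+1$ and rank one. Taking the image makes $Y_0$ an affine bundle over $\PP^l$, trivial over the standard charts. Taking the diagonal entries gives a morphism $Y_0\sr\Delta^l$, which sends the part over the coordinate subspace $\PP^\sigma$ into $\Delta^\sigma$. Pull all the data back to $Y_0$ and keep the notation, except that $S_\sigma$ now denotes the part of $S$ over $\PP^\sigma$.

The boundary of $u$, with supports in the complement to its domain, is the class of a cycle $W$ of codimension $n$ on $S$. The support of $W$ is disjoint from $S_\sigma$ for $\sigma\in\K$, and the class of $W$ in $H^{2n,n}(S,S_\K)$ is the obstruction to extending $u|_{S_\K}$ to $S$.

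{\em Step 2: a regular partial compactification.} The torsor $\bar J$ is the fiber over $1$ of a surjective linear form $t_1$ on a vector bundle ${\cal E}$ over $\bar U$. Put $\bar S={\cal E}\times\A^{b-1}$, with coordinates $t_2,\dots,t_b$ on the second factor. The morphism $\bar S\sr\bar U\times\A^b$ is smooth and has the zero section over $\bar U\times\{0\}$. Its part over $U\times\gm^b$ is identified with $S$ by scaling. Let $y_0,\dots,y_l$ be the coordinates on $\PP^l$. The scheme $\bar S$ is regular, and $D$ and the divisors of the $y_i$ and the $t_i$ form a strict normal crossing divisor on it. A local equation $t_0$ of $D$ gives, locally on $\bar S$, a morphism to $\PP^l\times\A^{b+1}$. Put $\varpi=(t_0t_1\cdots t_b)^\mu$, with $\mu$ so large that for all $\sigma\in\K$ one has locally
\begin{equation}\label{sep}
\varpi\in I_W+(y_i:i\notin\sigma).
\end{equation}
Here $I_W$ is the ideal of the closure of the support of $W$ in $\bar S$.

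There is a sequence ${\cal T}\sr\PP^l\times\A^{b+1}$ of blow-ups of toric strata of codimension two, lying over $\varpi=0$, which makes all the ideals $(y_i,\varpi)$ invertible \cite{Go}. The same sequence of blow-ups of strata of $\bar S$ gives a regular scheme $M\supset S$, which locally on $\bar S$ is the pull-back of ${\cal T}$. Let $F$ be the closure of $\bigcup_{\sigma\in\K}S_\sigma$ in $M$. At a point of the closure of $S_\sigma$ the functions $y_i/\varpi$, $i\notin\sigma$, are regular and vanish. Dividing (\ref{sep}) by $\varpi$ we see that the closure of $W$ in $M$ is disjoint from $F$.

{\em Step 3: moving.} Choose a smooth projective toric modification $\tilde\PP\sr\PP^l$ such that the image of every cone of ${\cal T}$ is a union of cones of $\tilde\PP$. Let ${\cal T}'$ be the closure of the torus in ${\cal T}\times\tilde\PP$. Every cone of the normalization of ${\cal T}'$ maps onto a cone of $\tilde\PP$. Counting dimensions of orbits we see that the fibers of ${\cal T}'\sr\tilde\PP$ have dimension at most $b+1$.

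Put $Y=Y_0\times_{\PP^l}\tilde\PP$ and denote base change from $Y_0$ to $Y$ by a subscript. Let $M'$ be the closure of $S_Y$ in $M_Y$. Locally it is contained in the pull-back of ${\cal T}'$, so the proper morphism $\rho:M'\sr\bar S_Y$ has fibers of dimension at most $b+1$. Let $\Lambda\subset M'$ be the inverse image of the zero section $\bar U_Y$. It is a closed subset of $M\times(Y\times T)$, and its fibers over $Y\times T$ have dimension at most
$$(j-1)+g+(b+1)=n.$$
Apply Proposition \ref{move} to $F$, $\Lambda$ and the closure of $W$. From now on we work over $R_\nu$.

Let $O=S-C_1$. On $O\times\A^1$ the set $C$ is disjoint from $O\times\{1\}$ and from $O_\sigma\times\A^1$ for $\sigma\in\K$. So ${\cal W}$ defines a class in $H^{2n,n}(O\times\A^1,O_\K\times\A^1)$ which is zero at $1$ and is the class of $W$ at $0$. By homotopy invariance the latter is zero. Therefore $u|_{O_\K}$ extends to a class $u'$ on $O$.

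Let $C'$ be the inverse image of $C_1$ in $M'$. The image of $\Lambda\cap C'$ in $Y\times T\times Q-Z_Y$ is closed, since $\Lambda$ is proper over this scheme, and it has finite fibers over $Y\times T$. Its union $Z'$ with $Z_Y$ is therefore closed in $Y\times T\times Q$ and finite over $Y\times T$. Let $U'\subset U_Y$ be the complement to the inverse image of $Z'$, and let ${\cal B}$ be the part of $\bar S_Y-\rho(C')$ over $U'$. Then ${\cal B}$ contains the zero section over $U'$, and ${\cal B}^\circ$ maps to $O$. Applying Lemma \ref{res} to the pull-back of $u'$ we get a map
\begin{equation}\label{ymap}
Y\sr\Omega^\infty\NN_{E_0}.
\end{equation}
By the same lemma it agrees with (\ref{kmap}) on any diagram of smooth $Y$-schemes which lies over the diagram $(\PP^\sigma)_{\sigma\in\K}$.

{\em Step 4: subdivision.} For cones $\tau\subset\tau'$ of $\tilde\PP$ take the affine chart of a maximal cone containing $\tau'$. In it consider the subspace on which the coordinates of the rays in $\tau$ are $0$ and the coordinates of the rays not in $\tau'$ are $1$. It does not depend on the chart, and its inverse image $A_{\tau\tau'}$ in $Y$ is an affine space. These spaces form a diagram indexed by the poset ${\cal I}$ of intervals $[\tau,\tau']$, ordered by inclusion. Sending an interval to the smallest $\sigma$ such that $A_{\tau\tau'}$ lies over $\PP^\sigma$ is a monotone map from ${\cal I}$ to the poset of faces.

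The intervals sent to faces of a given $\sigma$ are the intervals in the poset of those cones whose relative interiors lie in the open star of the cone of $\PP^\sigma$. This poset has the homotopy type of the open star, which is contractible. A poset and its poset of intervals have the same homotopy type. So ${\cal I}$ is contractible, and by Quillen's Theorem A the inverse image ${\cal I}_\K$ of $\K$ maps to $\K$ by a weak equivalence.

Let $A_\K$ and $A$ be the colimits of the presheaves $A_{\tau\tau'}$ over ${\cal I}_\K$ and ${\cal I}$. Then $|A_\K|\sr|\Delta_\K|$ is an equivalence and $|A|$ is contractible. The restriction of (\ref{kmap}) to $A_\K$ extends to $A$ by (\ref{ymap}). This proves the proposition.
\end{proof}

\subsection{Algebraic cobordism}\label{s5}
We use three known results.
\begin{enumerate}
\item[(A)] Let $\xi=\xi'\oplus\OO$ be a vector bundle on a smooth scheme $G$ and $\xi^\times$ the complement to its zero section. For a smooth $G$-scheme $S$ which is affine, the map from the simplicial set $\xi^\times(S\times\Delta^\bullet)$ to the space of maps $S\sr\xi^\times$ in the unstable motivic category over $G$ has a pointed homotopy section, natural in $S$. Indeed, $GL(\xi)/GL(\xi')$ is an affine bundle over $\xi^\times$, and for this quotient the corresponding map is an equivalence by \cite[II, Th.~2.4.2]{AHW}. The hypothesis of that theorem is the homotopy invariance of vector bundles on smooth affine $R$-schemes, due to Lindel and Popescu \cite[I, Sec.~5.2]{AHW}.
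\item[(B)] For a smooth $S$ and any $j$ the spectrum $\Gamma(S,MGL(j)[j])$ is $(-\dim S-1)$-connective. This is the stable connectivity theorem over a base of dimension one \cite{Dr}, \cite{DKO}, applied to the very effective spectrum $MGL$.
\item[(C)] $H\simeq MGL/(a_1,a_2,\dots)$, where $a_i$ has bidegree $(2i,i)$ \cite{BH}. Hence the fiber of $MGL\sr H$ is built by extensions and colimits from the spectra $MGL(i)[2i+e]$ with $i\ge1$ and $e\ge0$.
\end{enumerate}

\begin{lemma}\label{zero}
If $j$ is large then $|\NN_{MGL(j)}|\sr|\NN_{H(j)}|$ is zero on homotopy groups.
\end{lemma}
\begin{proof}
Let $\gamma$ be the tautological bundle of rank $r$ on a Grassmannian $\pi:G\sr Spec(R)$, and $g$ the relative dimension of $G$. By Atiyah duality \cite{Ay} the Thom spectrum of $\gamma$ is $\pi_*S^{\gamma\oplus T_G}$, where $S^\xi\in SH(G)$ denotes the sphere of a bundle $\xi$. Since $|\NN_E|$ commutes with colimits in $E$, a given class comes from an element $x$ of $\pi_*|\NN_{E'}|$, where $E'=\pi_*S^{\gamma\oplus T_G}(j-r)[-2r]$ for some $G$.

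The $m$-skeleton of the realization of a simplicial spectrum is the $m$-th suspension of the total fiber of its diagram on the faces of the $m$-simplex. So for $Y=\Delta^m$, with $m$ and $Z$ large enough, $x$ comes from a class on $U/\partial U$ with coefficients in $S^{\gamma\oplus T_G}(j-r)$. Here $\partial U$ is the colimit of the $U_\sigma$ over the proper faces. By Jouanolou's device choose $\bar J$ to be affine. Then $J$ is affine, being the complement to a Cartier divisor.

Put $\xi=\gamma\oplus T_G\oplus\OO^{j-r+b}$. It has rank $n=j+g+b$, and the suspension spectrum of the pointed space $\xi^\times$ is $S^\xi[-1]$. By compactness, for large $b$ our class is represented by an unstable map over $G$ from a simplicial suspension of $\gm^{\wedge b}\wedge(J/\partial J)$ to $\xi^\times$. We pull it back to $S/\partial S$, where $S=J\times\gm^b$. The residue recovers the original class.

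Let ${\cal Y}$ be the presheaf whose sections over $Y'$ are pairs consisting of a morphism $\phi:Y'\sr\Delta^m$ and a nowhere vanishing section $v$ of $\xi$ on $\phi^*S$. The pairs in which $v$ is the base point form a copy of $\Delta^m$. By (\ref{resmap}) we get a map
$${\cal Y}/\Delta^m\sr\Omega^\infty\NN_{E''},\qquad E''=\pi_*S^\xi(-b)[-b-1],$$
and $E''$ is a shift of $E'$. For each face $\sigma$ the simplicial set $\xi^\times(S_\sigma\times\Delta^\bullet)$ maps to $({\cal Y}/\Delta^m)(\Delta^\sigma\times\Delta^\bullet)$, which is naturally equivalent to $|{\cal Y}/\Delta^m|\simeq|{\cal Y}|$. Taking total fibers over the faces and using (A) we conclude that $x$ comes from a homotopy group of the space $|{\cal Y}|$.

By simplicial approximation $x$ is represented by a simplicial map $\K\sr{\cal Y}(\Delta^\bullet)$, where $\K$ is a triangulated sphere, embedded in some $l$-simplex. This is a compatible family of pairs $(\phi_\sigma,v_\sigma)$ on the faces $\Delta^\sigma$, $\sigma\in\K$. Compatible functions on faces of $\Delta^l$ extend to $\Delta^l$, so the $\phi_\sigma$ extend to a morphism $\phi:\Delta^l\sr\Delta^m$. Since $\phi^*S$ is affine and flat over $\Delta^l$, the $v_\sigma$ likewise extend to a section $v$ of $\xi$ on $\phi^*S$, which may have zeros.

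The morphism from $E''$ to the corresponding shift of $H(j)$ factors through $E''\wedge H$, which by the projection formula and the Thom isomorphism is the spectrum $E_0$ of (\ref{kmap}). Let $\theta\in H^{2n-1,n}(\xi^\times)$ be the class given by the Thom isomorphism. The image of $x$ in $\pi_*|\NN_{E_0}|$ is represented by the map (\ref{kmap}) defined by $u=v^*\theta$. This class is defined wherever $v\ne0$, so Proposition \ref{geom} applies. Thus the image of $x$ in $\pi_*|\NN_{H(j)}|$ vanishes after base change to $R_\nu$. Supports defined over $R$ are cofinal among those over $R_\nu$, so the finite \'etale transfer shows that this image is killed by $\nu$. As this holds for all large $\nu$, it is zero.
\end{proof}

\noindent{\bf Proof of Theorem \ref{vanish}}:
Consider the spectra $F_j=|\NN_{MGL(j)[j]}|$ for all large $j$. The $m$-th quotient of the skeletal filtration of $F_j$ is a direct summand of $\NN_{MGL(j)[j]}(\Delta^m)[m]$. By (B) the $F_j$ are therefore bounded below, uniformly in $j$.

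Suppose that they are not all zero, and let $e$ be the least integer such that $\pi_eF_j\ne0$ for some large $j$. By (C) the fiber of $F_j\sr|\NN_{H(j)[j]}|$ is built from positive shifts of the $F_{j'}$, $j'>j$. So it is $(e+1)$-connective and the map is injective on $\pi_e$. This contradicts Lemma \ref{zero}. Hence all the $F_j$ vanish, and by (C) so does $|\NN_{H(j)}|$.
\vskip 5mm

\subsection{Finite correspondences over regular schemes}\label{s6}
Let $X$ be regular and $V$ smooth and projective over $X$. The group $\zz_{tr}(V)(X)$ is freely generated by the integral closed subschemes of $V$ which are finite and surjective over a component of $X$, and base change between regular schemes is given by the Tor formula \cite[Ch.~2, Sec.~3]{VSF}. For $X'$ smooth over $X$ put
$$h(X',V)=R\Gamma_{Nis}(X',C_*\zz_{tr}(V)).$$

\begin{proposition}\label{comp}
Let $T$ and $Q$ be as in Section \ref{s4}. Let $X\subset T$ be a regular closed subscheme of pure codimension $e>0$, and let $V\subset X\times Q$ be a closed subscheme which is smooth over $X$ of relative dimension $q$. Put $j=k+e$. Then cycle classes define equivalences
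$$C_*\zz_{tr}(V)(X)\simeq h(X,V)\simeq\Gamma_V(T\times Q,H(j)[2j]).$$
\end{proposition}
\begin{proof}
The codimension of $V$ in $T\times Q$ is $j-q$. So $j$ is large, both for $V$ and for the empty subscheme. Write $\NN^V$ and $\NN^\emptyset$ for the two presheaves $\NN_{H(j)[2j]}$.

A closed subset $Z\subset Y\times V$ which is finite over $Y\times X$ has codimension at least $j$ in $Y\times T\times Q$. Its components of codimension $j$ are those which dominate a component of $Y\times X$. Hence, naturally in $Y$,
$$\colim_Z\Gamma_Z(Y\times T\times Q,H(j)[2j])=\zz_{tr}(V)(Y\times X).$$
These $Z$ are exactly the intersections with $Y\times V$ of the subsets used to define $\NN$. By excision, the cofiber of
$$\zz_{tr}(V)(Y\times X)\sr\Gamma_{Y\times V}(Y\times T\times Q,H(j)[2j])$$
is therefore the fiber of $\NN^\emptyset(Y)\sr\NN^V(Y)$. Apply $|-|$. By Theorem \ref{vanish} and homotopy invariance the first and third terms of the statement are equivalent.

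This equivalence is natural when $T$ is replaced by a smooth quasi-projective $T$-scheme $T'$ and $X$ by $X\times_TT'$. The third term has Nisnevich descent in $T'$, and direct image along a closed embedding is exact for the Nisnevich topology. This gives the equivalence with $h(X,V)$.
\end{proof}

\begin{lemma}\label{limit}
Let $X=\lim X_\alpha$ be a cofiltered limit with affine transition morphisms, where $X$ and the $X_\alpha$ are regular and noetherian. Let $V$ be the pull-back of a compatible system of smooth projective schemes $V_\alpha$ over $X_\alpha$. Then $h(X,V)=\colim h(X_\alpha,V_\alpha)$.
\end{lemma}
\begin{proof}
We first prove the same statement for $\zz_{tr}(V)(X)$. Let $Z$ be a generator. Then $\OO_Z$ is a perfect complex on $V$, and it descends to a perfect complex on some $V_\alpha$ with support finite over $X_\alpha$. By the Tor formula the relative cycle of this complex pulls back to $Z$.

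Suppose next that a relative cycle over $X_\alpha$ pulls back to zero over $X$. Let $X'$ be the reduced closure of the image of $X$ in $X_\alpha$. The cycle vanishes over the generic points of $X'$, and so over $X'$. Some transition morphism $X_\beta\sr X_\alpha$ factors through $X'$, and then the cycle vanishes over $X_\beta$.

It follows that on the \'etale $X$-schemes $U$ the map $C_*\zz_{tr}(V)(U)\sr\colim h(U_\alpha,V_\alpha)$ is a Nisnevich local equivalence. Its target has the Mayer--Vietoris property for distinguished squares, so it computes hypercohomology \cite[Prop.~3.1.16]{MV}.
\end{proof}

The projection $X\times\PP^1\sr X$ and the embedding $V\times\{\infty\}\sr V\times\PP^1$ define two direct summands of $h(X\times\PP^1,V\times\PP^1)$, given by commuting projectors. Let $\tilde h(X,V)$ be the quotient by their sum.

\begin{proposition}\label{reg}
For any regular $X$ and any smooth projective $V$ over $X$ the maps
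$$h(X,V)\sr h(X\times\A^1,V),\qquad h(X,V)\sr\tilde h(X,V),$$
given by pull-back and by product with the diagonal of $\PP^1$, are equivalences.
\end{proposition}
\begin{proof}
Suppose first that $X$ is connected, affine and of finite type over some $\zz_{(p)}$. Then Proposition \ref{comp} applies. The first map is an equivalence since $H$ is homotopy invariant. For the second, put $B=H^{*,*}_V(T\times Q)$. By the projective bundle formula the cohomology of $T\times\PP^1\times Q\times\PP^1$ with supports in $V\times\PP^1\times\PP^1$ is
$$B\oplus B\zeta_1\oplus B\zeta_2\oplus B\zeta_1\zeta_2,$$
where $\zeta_1$ and $\zeta_2$ are the classes of a point on the two lines. Its part of weight $j+1$ computes $h(X\times\PP^1,V\times\PP^1)$. The two direct summands correspond to $B\oplus B\zeta_2$ and $B\zeta_2\oplus B\zeta_1\zeta_2$, and our map is multiplication by the class $\zeta_1+\zeta_2$ of the diagonal. So it is an isomorphism onto the quotient $B\zeta_1$.

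In general the cofibers of the two maps satisfy Zariski descent on $X$, so by Lemma \ref{limit} we may assume that $X$ is local. By Popescu's theorem \cite{Po} every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\zz$. Each of these is a localization of a regular algebra of finite type over some $\zz_{(p)}$. We conclude by applying Lemma \ref{limit} twice.
\end{proof}

\subsection{Relative Tate motives}\label{s7}
Let $\XX$ be a simplicial scheme with regular terms. As in \cite{simp}, a smooth scheme $Y$ over $\XX_i$ represents a presheaf with transfers $\zz_{tr}(Y,i)$.

\vskip 3mm\noindent{\bf Proof of Theorem \ref{main}}:
It is enough to treat the shifts of $N=A\oo M({\cal V})$. Hypercohomology of noetherian schemes commutes with $A\oo^L-$. So by the first part of Proposition \ref{reg}, Lemma \ref{app} of the Appendix applies to $N$ and to $N\oo\zz_{tr}(\PP^1)$. It shows that for $Y$ noetherian
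\begin{equation}\label{hom}
Hom(\zz_{tr}(Y,i),N[a])=H^a(A\oo^Lh(Y,{\cal V}_i)),
\end{equation}
and that both sides of the map in the theorem take direct sums in $K$ to products.

Every $K$ is represented by a bounded above complex of direct sums of representable presheaves. Such a complex is the cone of an endomorphism of the direct sum of its bounded stupid truncations. So we may assume that $K=\zz_{tr}(Y,i)$ with $Y$ noetherian. We have $K\oo\zz_{tr}(\PP^1)=\zz_{tr}(Y\times\PP^1,i)$ and $\zz_{tr}(\PP^1)=\zz\oplus\zz(1)[2]$. By (\ref{hom}) the map in question is therefore obtained from $h(Y,{\cal V}_i)\sr\tilde h(Y,{\cal V}_i)$ by applying $A\oo^L-$ and taking cohomology. It is an isomorphism by Proposition \ref{reg}.

\vskip 5mm\noindent{\bf Proof of Corollary \ref{tate}}:
The object $A(q)[2q]$ is a direct summand of $A\oo M((\PP^1)^q)$, so Theorem \ref{main} gives the case $q\ge q'$. It reduces the other case to the vanishing of $Hom(K(1),A[a])$ for all $K$. As above we may take $K=\zz_{tr}(Y,i)$. The vanishing then holds because a constant sheaf on a regular scheme has no higher Nisnevich cohomology, so that $Y$ and $Y\times\PP^1$ have the same cohomology.

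\vskip 5mm\noindent{\bf Proof of Theorem \ref{chow}}:
We may assume that $X$ is connected. Embed it as a closed subscheme of positive codimension in an open subset $T$ of a projective space. The first statement follows from Proposition \ref{comp} and (\ref{hom}). For the second take $V=X\times(\PP^1)^q$ and divide by the images of the divisors at infinity. By the projective bundle formula what remains is $\Gamma_X(T,H(q+e)[2q+2e])$, which computes $CH^q(X,*)$.

\begin{remark}\rm
The construction of internal Hom-objects and of the slice filtration on $DT(\XX)$ in \cite[Lemmas 5.7--5.12]{simp} uses the base field only through \cite[Cor.~5.5]{simp}. By Corollary \ref{tate} these results hold, with the same proofs, over every simplicial scheme with regular terms.
\end{remark}

\subsection{Appendix: Bounded above complexes}
The category $DM^{eff}_-(\XX)$ is the quotient of the bounded above derived category of presheaves with transfers by a class $W(\XX)$. This class is generated, under triangles, direct summands and those direct sums which exist, by the Mayer--Vietoris complexes and the complexes $\zz_{tr}(Y\times\A^1,i)\sr\zz_{tr}(Y,i)$. We check that the usual description of morphisms remains valid for this definition.

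Call a complex locally acyclic if its components are acyclic for the Nisnevich topology. Let $\bar D$ be the quotient of the unbounded derived category by such complexes.

\begin{lemma}\label{app}
Let $\XX$ have regular terms.
\begin{enumerate}
\item For any complex $N$ one has $Hom_{\bar D}(\zz_{tr}(Y,i),N[a])=H^a_{Nis}(Y,N_i)$.
\item Let $N$ be a presheaf with transfers such that the hypercohomology of every $C_*N_i$ is homotopy invariant. Then for bounded above $K$
$$Hom_{DM^{eff}_-(\XX)}(K,N)=Hom_{\bar D}(K,C_*N).$$
\end{enumerate}
\end{lemma}
\begin{proof}
The Mayer--Vietoris complexes $P$ of noetherian schemes are compact. They are locally acyclic by \cite[Sec.~10.3]{CD}, since their components are direct sums of Mayer--Vietoris complexes. Take the cone of all morphisms from shifts of such $P$ to $N$, repeat, and pass to the colimit. We get a local quasi-isomorphism $N\sr N'$ where $N'$ has the Mayer--Vietoris property. By \cite[Prop.~3.1.16]{MV} the sections of $N'$ compute the hypercohomology of $N$. In particular the locally acyclic complexes form the localizing subcategory generated by the $P$, and $N'$ is right orthogonal to them. This proves the first statement.

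Next, a locally acyclic complex $L$ concentrated in degrees $\le0$ lies in $W(\XX)$. To see this, place $P$ in degrees $-2,-1,0$ and run the same construction using only the shifts $P[a]$ with $a\ge-1$. All the complexes which occur lie in degrees $\le0$, so the cone of the resulting morphism $L\sr L'$ is in $W(\XX)$. The presheaves of simplicial abelian groups corresponding to the $L'_i$ are locally contractible and take distinguished squares to homotopy cartesian squares of spaces. By the same proposition of \cite{MV} they are contractible, so $L'=0$.

Thus $DM^{eff}_-(\XX)$ is a quotient of the category of bounded above complexes modulo the locally acyclic ones. By truncation, that category is a full subcategory of $\bar D$. By the first statement $C_*N$ is right orthogonal to $W(\XX)$ in $\bar D$. Finally, the cone of $N\sr C_*N$ lies in $W(\XX)$, by the argument of \cite[Lemmas 9.15 and 14.4]{MVW}. This proves the second statement.
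\end{proof}

\end{document}
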